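# Complexity of regular covers of hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the complexity of regular covers of a hyperbolic 3-manifold is not asymptotically determined by their volume. Every finite-volume hyperbolic 3-manifold that is not glued from regular ideal tetrahedra has a finite cover with a tower of regular covers, converging to $H^3$, whose complexity exceeds the volume bound by a fixed factor. Consequently, the gradients of complexity and of integral simplicial volume depend on the choice of a residual chain of normal subgroups.

## §1. Introduction

Good upper bounds for the Matveev complexity $c(M)$ often come from geometry: cut loci give the smallest known spines of lens manifolds [3]. The hard part is to decide whether geometry also gives sharp lower bounds. Throughout, hyperbolic manifolds are connected, orientable, complete and of finite volume. For them $c(M)$ is the least number of tetrahedra in a singular triangulation, ideal if $M$ has cusps [19]. Straightening the tetrahedra gives
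$$c(M)\ge\|M\|=\operatorname{vol}M/v_3,\tag1$$
where $v_3$ is the volume of the regular ideal tetrahedron. Anisov [4] used (1) to find the complexity of infinitely many manifolds. Equality holds whenever $M$ is *tetrahedral*, that is, glued from regular ideal tetrahedra (see also [8]).

To see how good (1) is in general, one passes to covers. A *regular tower* over $M$ is a sequence of covers $M_k$ given by a decreasing chain of normal subgroups of finite index in $\pi_1M$ with trivial intersection. The ratios $c(M_k)/\deg M_k$ do not increase, and their limit is the *complexity gradient* of the tower. For closed $M$ one defines in the same way the gradient of the integral simplicial volume $\|M\|_{\mathbb Z}$, the least number of simplices in an integral fundamental cycle. Every regular tower converges to $H^3$, and for Betti numbers this forces the gradient to be independent of the tower [18].

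Francaviglia, Frigerio and Martelli [10] proved that in dimensions $n\ge4$ the analogue of (1) always fails to be sharp by a definite factor, because regular ideal simplices do not tile $H^n$. In dimension 3 this local obstruction is absent, and they found closed manifolds for which $c(M)/\|M\|$ is arbitrarily close to 1. Frigerio, Löh, Pagliantini and Sauer [11] showed that every closed hyperbolic 3-manifold has covers $\hat M$ with $\|\hat M\|_{\mathbb Z}/\|\hat M\|$ arbitrarily close to 1. The following question is raised for integral simplicial volume in [17, §3], and is equally natural for complexity.

**Question 1.** *Is the gradient independent of the tower?*

We show that the answer is negative for both invariants, even for regular towers.

**Theorem 1.** *Let $M$ be a hyperbolic 3-manifold that is not tetrahedral. Then there are a finite cover $M_0$ of $M$, a number $\varepsilon>0$, and a regular tower $(M_k)$ over $M_0$ such that*
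$$c(M_k)\ge(1+\varepsilon)\|M_k\|\qquad\text{for all }k\ge1.$$
*If $M$ is closed, then also $\|M_k\|_{\mathbb Z}\ge(1+\varepsilon)\|M_k\|$. The deck groups of $M_k\to M_0$ are products of alternating groups.*

All covers of a tetrahedral manifold give equality in (1), so the hypothesis is necessary.

The paper is organized as follows. In §2 we check that Theorem 1 also applies to some manifolds with tetrahedral covers. In §3 we show that a nearly minimal triangulation yields an almost equivariant field of regular tessellations of $H^3$ (Theorem 2). In §4 we prove that such fields are rigid on expanders. The covers are constructed in §5, using a base manifold chosen in the Appendix. In §6 we prove that they carry no such field (Theorem 3), which gives Theorem 1. Finally, in §7 we compare them with optimal towers and answer Question 1.

Several ideas have precedents. Efficient cycles were related to regular tessellations by Jungreis [13], and §3 is close in spirit to that paper and to [10]. A spectral gap is used to rigidify almost equivariant maps in [1, 12], and our use of two commuting subgroups is modelled on Popa's spectral gap rigidity [20]. Alternating quotients were obtained by regluing covers in [22]. The last step of Lemma 8 is the usual argument for generalized Bernoulli shifts, cf. [16].

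## §2. Digression: tetrahedral manifolds

Put $\mathbf G=\operatorname{PSL}_2(\mathbb C)$. A *tessellation* will always mean a tessellation of $H^3$ by regular ideal tetrahedra. Each such tetrahedron generates exactly one tessellation. The space of all tessellations is
$$Z=\mathbf G/\Gamma_\Delta,\qquad\Gamma_\Delta=\operatorname{PGL}_2(\mathbb Z[\omega]),\quad\omega=e^{2\pi i/3}.$$
A manifold is tetrahedral if and only if its fundamental group fixes a point of $Z$.

**Lemma 1.** *There is a hyperbolic manifold that is not tetrahedral but has a tetrahedral finite cover.*

*Proof.* Let $\Gamma_0(2)\subset\Gamma_\Delta$ consist of the matrices whose lower left entry is divisible by 2. It is normalized by $\left(\begin{smallmatrix}0&1\\2&0\end{smallmatrix}\right)$, and together they generate a lattice commensurable with $\Gamma_\Delta$. Let $N$ be the kernel of reduction modulo 7 on this lattice. A torsion element of $N$ would have order a power of 7, which is impossible in $\operatorname{PGL}_2(\mathbb Q(\omega))$. So $H^3/N$ is a manifold with a tetrahedral finite cover.

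The group $N$ contains $\left(\begin{smallmatrix}2&1\\2&2\end{smallmatrix}\right)^3=\left(\begin{smallmatrix}20&14\\28&20\end{smallmatrix}\right)$, for which $\operatorname{tr}^2/\det=200$. This number has odd valuation at the prime $2\in\mathbb Z[\omega]$. For elements of $\Gamma_\Delta$ it is a unit times a square. Hence $N$ is not conjugate into $\Gamma_\Delta$. ∎

## §3. Nearly minimal triangulations and tessellations

A right-invariant Riemannian metric on $\mathbf G$ descends to $Z$. Let $d$ be the minimum of 1 and the resulting distance. Each $\gamma\in\mathbf G$ acts on $(Z,d)$ with some Lipschitz constant $\ell_\gamma$. Fix $o\in H^3$, and let $w(z)$ be the distance from $o$ to the nearest center of a tetrahedron of $z$. The function $w$ is continuous and proper.

Averages over finite sets are denoted by $\mathbb E$. For maps $f,f'\colon X\to Z$ on a finite set, put
$$D(f,f')=\mathbb E_x\,d(f(x),f'(x)).$$
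If a group $\Gamma\subset\mathbf G$ acts on $X$, it acts on these maps by $(\gamma f)(x)=\gamma f(\gamma^{-1}x)$, with Lipschitz constants $\ell_\gamma$. The *defect* of $f$ at $\gamma$ is
$$D(\gamma f,f)=\mathbb E_x\,d(\gamma f(x),f(\gamma x)).$$

**Definition 1.** An *asymptotic tessellation* on a sequence of finite $\Gamma$-sets $X_i$ is a sequence of maps $f_i\colon X_i\to Z$ such that $\mathbb E\,w(f_i)$ is bounded and $D(\gamma f_i,f_i)\to0$ for every $\gamma\in\Gamma$.

**Theorem 2.** *Let $\hat M_i=H^3/\Gamma_i$ be finite covers of $M_0=H^3/\Gamma$. Suppose that $c(\hat M_i)/\|\hat M_i\|\to1$, or that $M_0$ is closed and $\|\hat M_i\|_{\mathbb Z}/\|\hat M_i\|\to1$. Then the sets $X_i=\Gamma/\Gamma_i$ carry an asymptotic tessellation.*

Fix a regular ideal tetrahedron $\Delta_0$ centered at the origin of the ball model. An oriented geodesic tetrahedron $\sigma$ is *$\alpha$-regular* if it is positively oriented and, for some $g\in\mathbf G$, the vertices of $g^{-1}\sigma$ are within Euclidean distance $\alpha$ of those of $\Delta_0$. We then write $\Delta(\sigma)=g\Delta_0$. Convergence of tetrahedra means convergence of their vertices. When the limit is nondegenerate, the indicator functions converge almost everywhere.

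**Lemma 2.** a) *For every $\alpha>0$, any tetrahedron with algebraic volume sufficiently close to $v_3$ is $\alpha$-regular.*

b) *Let $\sigma_i,\sigma_i'$ be $\alpha_i$-regular, where $\alpha_i\to0$, and let them have a common face on which they induce opposite orientations. If $\sigma_i$ converges to a regular ideal tetrahedron $\Delta$, then $\sigma_i'$ and $\Delta(\sigma_i')$ converge to the mirror image of $\Delta$ in that face.*

*Proof.* a) A tetrahedron has surface area at most $4\pi$, so a lower bound on its volume bounds its inradius from below. Move the incenter to the origin. A sequence of tetrahedra with volumes tending to $v_3$ then subconverges to a nondegenerate tetrahedron. Volume is continuous at such tetrahedra, and only the regular ideal one has volume $v_3$; see [10].

b) The isometries normalizing $\sigma_i'$ take triples converging to three distinct ideal points to triples with the same property. Hence they form a bounded sequence. Any limit of $\sigma_i'$ is therefore a regular ideal tetrahedron with the given face. The orientations force it to lie on the side opposite to $\Delta$. ∎

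*Proof of Theorem 2.* We mostly omit the index $i$. Lift a minimal triangulation, or a minimal integral cycle, to $H^3$ and straighten it. We get a $\Gamma_i$-invariant family $\mathcal S$ of oriented geodesic tetrahedra, possibly degenerate, with $n=(1+o(1))\|\hat M_i\|$ orbits. Their faces are paired with opposite orientations. Since straightening preserves the degree (see [9] for the cusped case),
$$\sum_{\sigma\in\mathcal S}\operatorname{sgn}(\sigma)\,1_\sigma=1\quad\text{almost everywhere}.\tag2$$
Thus the algebraic volumes of the $n$ orbits add up to $(1-o(1))nv_3$. By Lemma 2a), there are $\alpha_i\to0$ such that all but $o(n)$ orbits are $\alpha_i$-regular. Call these tetrahedra *good*, and choose $\Delta(\sigma)$ equivariantly. The *center* and the *tessellation* of a good $\sigma$ are those of $\Delta(\sigma)$, and its *core* is $\sigma\cap\Delta(\sigma)$. The volumes of the cores tend to $v_3$ uniformly. By (2), the cores cover all of $\hat M_i$ except for volume $o(n)$.

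For $x=\gamma\Gamma_i$ put $\mathcal S_x=\gamma\mathcal S$, so that $\mathcal S_{sx}=s\mathcal S_x$ for $s\in\Gamma$. Let $B_R$ be the ball of radius $R$ about $o$. If $\varphi\ge0$ is $\Gamma_i$-invariant, then
$$\mathbb E_{x=\gamma\Gamma_i}\int_{B_R}\varphi\circ\gamma^{-1}\le\frac{m_R}{|X_i|}\int_{\hat M_i}\varphi,\tag3$$
where $m_R$ is the maximal multiplicity of $B_R\to M_0$. Note that $n/|X_i|\to\|M_0\|$.

Let $X'$ be the set of $x$ for which the cores of $\mathcal S_x$ cover at least half of $B_1$. By (3), $|X'|/|X_i|\to1$. For $x\in X'$, choose a good $\sigma(x)\in\mathcal S_x$ whose center is nearest to $o$, at distance $u(x)$, and let $f(x)$ be its tessellation. Outside $X'$, let $f$ take a fixed value and put $u=0$.

Apply (3) to the sum, over good $\sigma$, of the function equal to $1+\operatorname{dist}(\cdot,\text{center of }\sigma)$ on the core of $\sigma$ and to zero elsewhere. The distance to the center is integrable on $\Delta_0$, so $\mathbb E\,u\le b$ for a constant $b$. Since $w(f(x))\le u(x)$ on $X'$, the averages $\mathbb E\,w(f)$ are bounded.

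We claim that, for fixed $R,\theta>0$ and for all $x$ outside a set of density $o(1)$, the tessellations of any two good members of $\mathcal S_x$ with centers in $B_R$ are within $\theta$ of each other.

Choose $r$ so that, in any tessellation, a tetrahedron centered in $B_R$ can be joined to any tetrahedron meeting $B_{R+1}$ by at most $r$ face crossings. Let $Y_x$ be the union of the members of $\mathcal S_x$ that are at most $r$ face crossings from a member that is not good. These form $o(n)$ orbits. By (3), $\operatorname{vol}(Y_x\cap B_{R+1})=o(1)$ for all $x$ outside a set of density $o(1)$.

Suppose that the claim fails for a sequence of such $x$, with tetrahedra $\sigma_i,\tau_i$. We may assume that $\sigma_i\to\Delta$ and $\tau_i\to\Delta'$. Since $\sigma_i$ fills a definite volume in $B_{R+1}$, all tetrahedra within $r$ crossings of it are good. Let $\Delta''$ be a tetrahedron in the tessellation of $\Delta$ that meets $\Delta'\cap B_{R+1}$ in positive volume. Repeated use of Lemma 2b) gives good $\sigma_i''\in\mathcal S_x$ converging to $\Delta''$. By (2), almost every point outside $Y_x$ lies in exactly one member of $\mathcal S_x$. Hence $\sigma_i''=\tau_i$ for large $i$, and $\Delta''=\Delta'$. So the two tessellations have the same limit, a contradiction. This proves the claim.

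Now fix $s\in\Gamma$. If $x,sx\in X'$, then $\sigma(x)$ and $s^{-1}\sigma(sx)$ both belong to $\mathcal S_x$. Their centers are within $u(x)$ and $u(sx)+\operatorname{dist}(o,so)$ of $o$. The claim and Markov's inequality give, for large $R$,
$$D(sf,f)\le\ell_s\theta+\frac{2b}{R-\operatorname{dist}(o,so)}+o(1).$$
Since $R$ and $\theta$ are arbitrary, the defect tends to zero. ∎

## §4. Expanders and rigidity

Let a group with a finite generating set $S$ act on a finite set $X$. We call $X$ a *$\kappa$-expander* if
$$\sum_{s\in S}\|s\xi-\xi\|^2\ge\kappa^2\|\xi\|^2\tag4$$
for all functions $\xi$ on $X$ with mean zero. Such an action is transitive. If $X$ is a finite quotient group with the left action, then (4) holds in every unitary representation of that quotient without invariant vectors.

**Lemma 3.** *Let $\Lambda\subset\mathbf G$ be a non-elementary discrete group with a finite generating set $S$, and let $\kappa,b>0$. There is $\delta>0$ with the following property. For every $\eta>0$ there is $\epsilon>0$ such that, whenever $X$ is a $\kappa$-expander and $f,f'\colon X\to Z$ have $\mathbb E\,w\le b$ and defects at most $\epsilon$ on $S$, either $D(f,f')\le\eta$ or $D(f,f')\ge\delta$.*

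*Proof.* The projectivized Lie algebra $\mathbb P(\mathfrak g)$ is the space of unordered pairs of points of $\partial H^3$. A finite measure on it that is invariant under a loxodromic element is carried by pairs of fixed points of that element. Hence $\Lambda$ preserves no nonzero finite measure. By compactness, there is $\tau\in(0,1/2)$ such that no measure $m$ with mass in $[1/2,1]$ satisfies $\|s_*m-m\|\le2\tau$ in total variation for all $s\in S$.

Put $K=\{w\le2b/\tau\}$. Choose a neighborhood $U$ of $1\in\mathbf G$ so small that on $U\cup\bigcup_{s\in S}sUs^{-1}$ the logarithm is defined and $u\mapsto uz$ is injective for each $z\in K$. Choose $r\in(0,1)$ so that $d(z,z')<r$ implies $z'\in Uz$. Put $\delta=r\tau/2$.

Suppose that the conclusion fails for some $\eta$, along a sequence with $\epsilon\to0$. The distributions of the pairs $(f(x),f'(x))$ are tight. They subconverge to a $\Lambda$-invariant probability measure $\nu$ on $Z\times Z$ with
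$$\eta\le\int d\,d\nu\le\delta,\qquad\nu(K\times Z)\ge1-\tau/2.$$
Inequality (4) passes to the limit for bounded Lipschitz functions, and then holds for all functions of mean zero in $L^2(\nu)$. So $\nu$ is ergodic. The diagonal is invariant and does not have full measure, hence it is null. Therefore the set
$$\mathcal E=\{(z,uz)\mid z\in K,\ u\in U\setminus\{1\}\}$$
has measure at least $1-\tau$.

Define $\beta\colon\mathcal E\to\mathbb P(\mathfrak g)$ by $\beta(z,uz)=[\log u]$. By the choice of $U$, we have $\beta(sp)=s\beta(p)$ whenever $p$ and $sp$ lie in $\mathcal E$. Thus $m=\beta_*(\nu|_{\mathcal E})$ satisfies $\|s_*m-m\|\le2\tau$ for all $s\in S$, a contradiction. ∎

Write $m(G)$ for the least dimension of a nontrivial representation of a finite group $G$. We will use that $m(\operatorname{Alt}(n))=n-1$ for $n\ge6$ and that $m(\operatorname{PSL}_2(\mathbb F_p))\ge(p-1)/2$.

**Lemma 4.** *Fix a group with a finite generating set $S$, and put $\kappa_1=\kappa^2/(3\sqrt{|S|})$.*

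a) *Let a finite quotient $G$ be a $\kappa$-expander, and let $W$ be a finite-dimensional unitary representation of $G$ without invariant vectors. Let $U_s$, $s\in S$, be arbitrary unitary operators on a space $V$ with $\dim V\le m(G)/4$. Then for all $\xi\in V\otimes W$,*
$$\sum_{s\in S}\|(U_s\otimes s)\xi-\xi\|^2\ge\kappa_1^2\|\xi\|^2.$$

b) *If finite quotients $G_1,\dots,G_k$ are $\kappa$-expanders and $m(G_j)\ge4\prod_{l<j}|G_l|$ for all $j$, then $G_1\times\dots\times G_k$ is a $\kappa_1$-expander.*

*Proof.* a) Regard a unit vector $\xi$ as an operator $P\colon V^*\to W$. Put $T=(PP^*)^{1/2}$ and $\theta_s=\|(U_s\otimes s)\xi-\xi\|$. We use Schatten norms. Then $\|T\|_2=1$ and $\|sT^2s^{-1}-T^2\|_1\le2\theta_s$. The Powers–Størmer inequality gives $\|sTs^{-1}-T\|_2^2\le2\theta_s$.

Let $T_0$ be the average of the $G$-conjugates of $T$. Its eigenspaces have dimension at least $m(G)$, so $\|T_0\|_\infty\le\|T_0\|_2/\sqrt{m(G)}$. Since $T$ has rank at most $m(G)/4$, we also have $\|T\|_1\le\sqrt{m(G)}/2$. Hence $\|T_0\|_2^2=\langle T,T_0\rangle\le\|T_0\|_2/2$, and so $\|T-T_0\|_2^2\ge3/4$. Applying (4) to the conjugation action gives $3\kappa^2/4\le2\sum\theta_s$. The Cauchy–Schwarz inequality finishes the proof.

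b) The functions of mean zero form the orthogonal sum of the invariant subspaces $\ell^2(G_1\times\dots\times G_{j-1})\otimes\ell^2_0(G_j)$. Apply a) to each of them. ∎

## §5. Alternating covers

By Kassabov's theorem [15], there is $L$ such that the groups $\operatorname{Alt}(n)$, for large $n$, have generating $L$-tuples that make them $\kappa$-expanders with $\kappa>0$ independent of $n$.

**Lemma 5.** *Every hyperbolic manifold $M$ that is not tetrahedral has a finite cover $M_0=H^3/\Gamma$ with the following properties.*

a) *$\Gamma$ retracts onto a subgroup $E=C*C'*\Lambda*F$. Here $C,C'$ are closed surface groups, $F$ is free of rank $L$, and $\Lambda$ is a nonabelian free group of finite rank that fixes no point of $Z$.*

b) *There are a finitely generated subgroup $A\supset E$ and injections $\iota\colon C\to A$, $\iota'\colon C'\to A$ such that*
$$\Gamma=\langle A,t,t'\mid tct^{-1}=\iota(c),\ t'c't'^{-1}=\iota'(c')\ \ (c\in C,\ c'\in C')\rangle.$$

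For the proof see the Appendix. Generate $\Gamma$ by a set $S$ consisting of $t$, $t'$ and finitely many elements of $A$, including free generators of $\Lambda$ and $F$. Projecting $E$ to its free factors gives retractions $r_C\colon\Gamma\to C$ and $r_F\colon\Gamma\to F$. Killing $A$ gives a homomorphism $\vartheta$ from $\Gamma$ to the free group on $t,t'$.

**Lemma 6.** *For infinitely many primes $p$ there are homomorphisms $\rho\colon\Gamma\to Q=\operatorname{PSL}_2(\mathbb F_p)$ such that each nontrivial element of $\Gamma$ survives for large $p$, and the groups $Q$ are $\kappa$-expanders for $\Lambda$, with $\kappa>0$ independent of $p$.*

*Proof.* By Mostow–Prasad rigidity, we may take $\Gamma\subset\operatorname{PSL}_2(\mathcal O[1/N])$, where $\mathcal O$ is the ring of integers of a number field. Reduce modulo prime ideals of degree one.

A nontrivial element of word length $l$ has a nonzero off-diagonal entry or a nonzero difference of diagonal entries. The numerator of its norm is at most $e^{O(l)}$, so the element survives when $l\le\tau\log p$, for a fixed $\tau>0$. Thus the free generators of $\Lambda$ give Cayley graphs of girth at least $\tau\log p$.

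For large $p$ they generate $Q$, since proper subgroups of $Q$ are metabelian or have order at most 60. By Bourgain and Gamburd [7], Cayley graphs of $\operatorname{SL}_2(\mathbb F_p)$ of fixed degree and girth at least $\tau\log p$ are uniform expanders. ∎

Fix such a $p$, an integer $R\ge1$ and a large integer $n$. Let $T$ be the ball of radius $R$ in the left Cayley tree of the free group on $t,t'$. Let $T'$ be the set of its maximal $t$-segments $\{g,tg,\dots,t^mg\}$, $m\ge0$. Let $Y$ be a set of $n$ points. Put
$$\Omega^0=(T\sqcup T')\times Q,\qquad\Omega=\Omega^0\sqcup Y.$$
The copies of $Q$ will be called *sheets*. Start with the following action $\pi_0$ of $\Gamma$ on $\Omega$:

- on each sheet over $T$, by left multiplication through $\rho$;
- on each sheet over $T'$, by left multiplication through $\rho\circ r_C$;
- on $Y$, through $r_F$ followed by the homomorphism $F\to\operatorname{Alt}(Y)$ given by Kassabov's generators.

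All these permutations are even. We now reglue along the two surfaces.

Define a permutation $\mu$ of $T\sqcup T'$ by closing each maximal $t$-segment into a cycle through the corresponding point of $T'$:
$$g\mapsto tg\mapsto\dots\mapsto t^mg\mapsto\{g,\dots,t^mg\}\mapsto g.$$
Define a permutation $\mu'$ of $T$ by closing each maximal $t'$-segment into a cycle directly.

Let $\lambda$ be a permutation of $\Omega$ equal to $\mu\times\mathrm{id}$ on $\Omega^0$. Let $\lambda'$ be a permutation of $\Omega$ that equals $\mu'\times\mathrm{id}$ on $T\times Q$ and sends $T'\times Q$ into $Y$. Composing with transpositions of $Y$ if necessary, we make both of them even.

The group $C$ acts in the same way on all sheets and trivially on $Y$, so it commutes with $\lambda$. The group $C'$ acts in the same way on all sheets over $T$ and trivially elsewhere, so it commutes with $\lambda'$. By Lemma 5b), the formulas
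$$\pi|_A=\pi_0|_A,\qquad\pi(t)=\pi_0(t)\lambda,\qquad\pi(t')=\pi_0(t')\lambda'$$
define a homomorphism $\pi\colon\Gamma\to G=\operatorname{Alt}(\Omega)$. From now on $\Gamma$ acts through $\pi$. Put $G'=\operatorname{Alt}(Y)\subset G$.

**Lemma 7.** a) *If $\gamma$ has length at most $R$ and $\rho(\gamma)\ne1$, then $\pi(\gamma)\ne1$.*

b) *The group $\pi(\Lambda)$ is a copy of $Q$ commuting with $G'$. On $\Lambda*F$, the homomorphism $\pi$ has the form $(\rho,\psi)$, with values in $Q\times G'$. Here $\psi$ kills $\Lambda$ and takes the generators of $F$ to Kassabov's generators.*

c) *Every $\varphi\in\ell^2(\Omega)$ supported in $\Omega^0$ satisfies $\|\varphi\|\le11\,(\|t\varphi-\varphi\|+\|t'\varphi-\varphi\|)$.*

*Proof.* Such an element $\gamma$ takes $(1,q)$ to $(\vartheta(\gamma),\rho(\gamma)q)$, which proves a). Statement b) follows from $\Lambda*F\subset A\cap\ker r_C$.

For c), put $e=\|t\varphi-\varphi\|+\|t'\varphi-\varphi\|$. Let $a(g)$ be the norm of $\varphi$ on the sheet over $g$. Since $t'$ takes $T'\times Q$ into $Y$, we have $\|a|_{T'}\|\le e$. The elements $t,t'$ permute the sheets according to $\mu,\mu'$. Hence the squares of the differences of $a$ along all steps of $\mu$ and $\mu'$ add up to at most $e^2$.

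These steps include all edges of $T$. Moreover, each leaf of $T$ is one $\mu$-step from a point of $T'$, and each point of $T'$ lies on two such steps. So the norm of $a$ on the leaves is at most $3e$. Every other vertex has at least three children. Comparing its value with the average over its children gives
$$\|a|_T\|\le\|a|_T\|/\sqrt3+e+3e.$$
Thus $\|a|_T\|\le10e$. ∎

**Lemma 8.** *There is $\kappa>0$, independent of $p$ and $R$, such that $G$ is a $\kappa$-expander for $\Gamma$ whenever $n$ is sufficiently large in terms of $p$ and $R$. In particular, $\pi$ is then onto.*

*Proof.* Below, $O(\cdot)$ is uniform in all parameters, and $o(1)$ refers to $n\to\infty$ with $p,R$ fixed. Let $\xi$ be a function on $G$ with mean zero and norm one, for the uniform probability measure. Suppose that $\|s\xi-\xi\|\le e$ for $s\in S$.

Average $\xi$ on the left over $Q$ and then over $G'$. By Lemmas 6 and 7b) and Kassabov's theorem, each step changes it by $O(e)$. We obtain a left $G'$-invariant function $\xi'$ with $\|\xi-\xi'\|=O(e)$.

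The value $\xi'(x)$ depends only on the injection $x^{-1}|_{\Omega^0}$. Consider the space of all maps $y\colon\Omega\to\Omega$ with the uniform measure, on which $\Gamma$ acts by permuting coordinates. Define $\Xi(y)$ to be the corresponding value of $\xi'$ when $y|_{\Omega^0}$ is injective, and zero otherwise.

Given any injective $y|_{\Omega^0}$, the probability that $y$ fails to be injective on $\Omega^0\cup s\Omega^0$ is at most $4|\Omega^0|^2/n$. The same holds with $\Omega^0$ and $s\Omega^0$ interchanged. It follows that $\Xi$ has mean zero and
$$\|\Xi\|=1-O(e)-o(1),\qquad\|s\Xi-\Xi\|=O(e)+o(1).$$

Write the orthogonal (Hoeffding) decomposition $\Xi=\sum_U\Xi_U$. Here $U$ runs over the nonempty subsets of $\Omega^0$, and $\Xi_U$ depends only on the coordinates in $U$ and has mean zero in each of them. Put
$$\varphi(v)=\Bigl(\sum_{U\ni v}\|\Xi_U\|^2/|U|\Bigr)^{1/2},\qquad v\in\Omega.$$
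Then $\varphi$ is supported in $\Omega^0$ and $\|\varphi\|=\|\Xi\|$. The construction is equivariant, so the triangle inequality gives $\|s\varphi-\varphi\|\le\|s\Xi-\Xi\|$. Lemma 7c) now yields $1\le O(e)+o(1)$, which bounds $e$ from below. ∎

We apply the construction for $j=1,2,\dots$, with $R=j$, and mark the resulting objects with the index $j$. For a finite set $J$ of indices, write $G_J$, $G'_J$, $Q_J$ for the corresponding products. The parameters are chosen successively as follows.

First choose $p_j$ so that $\rho_j$ kills no nontrivial element of length at most $j$, and $m(Q_j)\ge4\prod_{l<j}|Q_l|$.

For $J\subset\{1,\dots,j\}$, the maps $Q_J\to Z$ with $\mathbb E\,w\le j$ form a compact set. Let $N_j\ge1$ bound the sizes of the $(1/j)$-separated subsets of all these sets. Then choose $n_j$ so large that Lemma 8 applies and
$$n_j\ge j\,|\Omega_j^0|,\qquad m(G'_j)=n_j-1\ge4N_j\prod_{l<j}|G_l|.\tag5$$

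By Lemma 4b), there is $\kappa>0$ such that every $G_J$ is a $\kappa$-expander for $\Gamma$ and every $Q_J$ is a $\kappa$-expander for $\Lambda$. Let $M_J\to M_0$ be the regular cover with deck group $G_J$.

## §6. Tessellations of the alternating covers

**Theorem 3.** *If $\min J_i\to\infty$, then the $\Gamma$-sets $G_{J_i}$ carry no asymptotic tessellation.*

For $f\colon G_J\to Z$ and $g\in G_J$, put $f^g(x)=f(xg)$. This map has the same defects and the same distribution as $f$. We will show that an asymptotic tessellation is almost invariant under all these right translations. The main step concerns the last factor.

**Lemma 9.** *Let $h_i\colon G_{J_i}\to Z$ be an asymptotic tessellation, and suppose that $j=\max J_i\to\infty$. Then $D(h_i^g,h_i)\to0$ uniformly over the 3-cycles $g\in G_j$.*

*Proof.* Omit the index $i$, and let $\mathbb E\,w(h)\le b$. We first prove that
$$\mathbb E_{x\in G_J}\,\mathbb E_{g'\in G_j'}\ d(h(g'x),h(x))\to0.\tag6$$

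For $x\in G_J$, define the *slice* $h_x\colon Q_J\to Z$ by $h_x(q)=h(qx)$. By Lemma 7b), the group $\Lambda*F$ acts on $G_J$ through a homomorphism $(\rho,\psi)$ to $Q_J\times G'_J$. Let it act on $Q_J$ through $\rho$. Since the two factors commute,
$$\mathbb E_x\,D(\gamma h_x,h_{\psi(\gamma)x})=D(\gamma h,h)\to0\qquad(\gamma\in\Lambda*F).\tag7$$
In particular, most slices are almost fixed by $\Lambda$.

Fix $\theta>0$. Apply Lemma 3 to $\Lambda$ with the bound $b/\theta$, obtaining $\delta$. Let $\ell\ge1$ be a Lipschitz constant for the generators of $F$ and their inverses. Choose $\eta\le\theta$ with $4\ell\eta<\delta$, and take the corresponding $\epsilon$.

Let $\mathcal G$ be the set of maps $Q_J\to Z$ with $\mathbb E\,w\le b/\theta$ and with defects at most $\epsilon$ on the generators of $\Lambda$. Any two members of $\mathcal G$ are either at most $\eta$ or at least $\delta$ apart. Thus being at most $\eta$ apart is an equivalence relation. Let $\mathcal K$ be its set of classes. For large $j$ we have $|\mathcal K|\le N_j$.

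For a generator $s$ of $F$, say that a class $k$ *precedes* a class $k'$ if $D(s\phi,\phi')\le\eta$ for some $\phi\in k$ and $\phi'\in k'$. Two successors of one class have representatives at most $(2+\ell)\eta<\delta$ apart, so they coincide. Two predecessors of one class have representatives at most $3\ell\eta<\delta$ apart, so they coincide too. This relation therefore extends to a permutation of $\mathcal K$. Let $U_s$ be the corresponding unitary operator on $\mathbb C^{\mathcal K}$.

Define $\xi\colon G_J\to\mathbb C^{\mathcal K}$ by letting $\xi(x)$ be the basis vector of the class of $h_x$ if $h_x\in\mathcal G$, and zero otherwise. By (7) and Markov's inequality,
$$\|\xi\|^2\ge1-\theta-o(1),\qquad\mathbb E_x|\xi(\psi(s)x)-U_s\xi(x)|^2\le4\theta+o(1).$$

Let $\bar\xi$ be the left average of $\xi$ over $G_j'$. On each coset $G'_Jx$, the difference $\xi-\bar\xi$ belongs to
$$\bigl(\mathbb C^{\mathcal K}\otimes\ell^2(G'_{J\setminus\{j\}})\bigr)\otimes\ell^2_0(G_j').$$
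By (5), the first factor has dimension at most $m(G_j')/4$. Apply Lemma 4a) to $F$ on each coset and sum. This gives $\|\xi-\bar\xi\|^2\le O(\theta)+o(1)$, where the constant depends only on Kassabov's constants.

Hence $\|\bar\xi\|^2\ge1-O(\theta)-o(1)$. But $\|\bar\xi\|^2$ is the probability that $h_x$ and $h_{g'x}$ lie in the same class of $\mathcal G$. The left side of (6) equals $\mathbb E\,D(h_{g'x},h_x)$, so it is at most $\eta+O(\theta)+o(1)$. Since $\theta$ is arbitrary, (6) follows.

Now put $v(x)=\mathbb E_{g'}\,d(h(g'x),h(x))$, and let $g\in G_j$ be a 3-cycle. The element $xgx^{-1}$ is a uniformly distributed 3-cycle of $\Omega_j$. By (5), it lies in $G_j'$ with probability at least $1-3/j$. In that case $x$ and $xg$ belong to the same coset $G_j'x$, and so $d(h(xg),h(x))\le v(x)+v(xg)$. Therefore
$$D(h^g,h)\le2\,\mathbb E\,v+3/j\to0.\qquad∎$$

*Proof of Theorem 3.* Suppose that $f_i\colon G_{J_i}\to Z$ is an asymptotic tessellation with $\mathbb E\,w(f_i)\le b$. Apply Lemma 3 to $\Gamma$. There are $\delta>0$ and $\eta_i\to0$ such that, for large $i$ and every $g\in G_{J_i}$, the distance $D(f_i^g,f_i)$ is either at most $\eta_i$ or at least $\delta$. Once $2\eta_i<\delta$, the triangle inequality shows that
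$$W_i=\{g\mid D(f_i^g,f_i)<\delta\}$$
is a subgroup. This is what prevents errors from accumulating over the factors of $G_{J_i}$.

Let $j$ be the largest element of $J_i$ such that $G_j\not\subset W_i$. Let $J^-$ consist of the elements of $J_i$ not exceeding $j$, with $J^-=\varnothing$ if there is no such $j$. Put $J^+=J_i\setminus J^-$, so that $G_{J^+}\subset W_i$.

For $y\in G_{J^+}$, consider the map $(x^-,x^+)\mapsto f_i(x^-,y)$. On average over $y$, its distance from $f_i$ is at most $\eta_i$, and its mean value of $w$ is at most $b$. So some choice of $y$ gives a map $h_i$, depending only on $x^-$, with
$$D(h_i,f_i)\le3\eta_i,\qquad\mathbb E\,w(h_i)\le3b.$$
Since $D(\gamma h_i,h_i)\le D(\gamma f_i,f_i)+3(1+\ell_\gamma)\eta_i$, the maps $h_i$ form an asymptotic tessellation on the sets $G_{J^-}$.

If $J^-$ is empty for infinitely many $i$, then the corresponding $h_i$ are points of a compact subset of $Z$. They subconverge to a point fixed by $\Gamma$, contrary to Lemma 5a).

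Otherwise $j\ge\min J_i\to\infty$. By Lemma 9, for large $i$ every 3-cycle $g\in G_j$ satisfies
$$D(f_i^g,f_i)\le D(h_i^g,h_i)+6\eta_i<\delta.$$
The 3-cycles generate $G_j$, so $G_j\subset W_i$. This contradicts the choice of $j$. ∎

*Proof of Theorem 1.* There are $j_0$ and $\varepsilon>0$ such that $c(M_J)\ge(1+\varepsilon)\|M_J\|$ for every finite nonempty $J\subset[j_0,\infty)$. Indeed, otherwise we could find sets $J_i$ with $\min J_i\to\infty$ and $c(M_{J_i})/\|M_{J_i}\|\to1$, contradicting Theorems 2 and 3. The same argument applies to $\|M_J\|_{\mathbb Z}$ in the closed case.

Take $M_k=M_J$ with $J=\{j_0,\dots,j_0+k-1\}$. These covers are regular and nested. By Lemma 7a) and the choice of the primes, their fundamental groups have trivial intersection. ∎

## §7. Optimal towers

We now compare the towers of Theorem 1 with towers along which (1) is sharp.

**Theorem 4.** a) *There is a hyperbolic 3-manifold with two regular towers that have different complexity gradients.*

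b) *Every closed hyperbolic 3-manifold has a finite cover with two regular towers that have different gradients of integral simplicial volume.*

c) *On closed hyperbolic 3-manifolds, the ratio $c(M)/\|M\|$ has no limit as the injectivity radius tends to infinity. Its lower limit is 1 and its upper limit is greater than 1.*

*Proof.* For any $M_0$, let $\mathcal T$ be the regular tower whose $k$th group is the intersection of all subgroups of index at most $k$. Every finite cover of $M_0$ is covered by almost all members of $\mathcal T$. The ratios $c/\|\cdot\|$ and $\|\cdot\|_{\mathbb Z}/\|\cdot\|$ do not increase under covers. So the gradients of $\mathcal T$ are the infima over all finite covers.

a) Apply Theorem 1 to the manifold of Lemma 1. The resulting $M_0$ has a tetrahedral cover, so the complexity gradient of $\mathcal T$ is $\|M_0\|$. The tower of Theorem 1 has gradient at least $(1+\varepsilon)\|M_0\|$.

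b) A closed manifold is not tetrahedral, so Theorem 1 applies. By [11], the gradient of integral simplicial volume along $\mathcal T$ is $\|M_0\|$.

c) By [10], there are closed manifolds with ratio arbitrarily close to 1. They have covers of arbitrarily large injectivity radius and no larger ratio. On the other hand, the injectivity radius tends to infinity along the towers of Theorem 1 over closed manifolds. ∎

*Remarks.* 1. The covers in Theorem 1 are regular over $M_0$. We do not prove that they can be chosen regular over $M$ itself, and the proof gives no numerical value of $\varepsilon$.

2. Congruence quotients enter only as auxiliary sheets. We do not know whether congruence covers of a closed hyperbolic manifold make (1) asymptotically sharp.

## Appendix: the base manifold

*Proof of Lemma 5.* Put $\Pi=\pi_1M$. We first construct $\Lambda$.

Start with a Schottky subgroup $\langle u,v\rangle\subset\Pi$. Its fixed set in $Z$ is compact. Indeed, if $u$ fixes $z$, then the axis of $u$ projects to a closed geodesic of bounded length in $H^3/\operatorname{Stab}(z)\cong H^3/\Gamma_\Delta$. Such geodesics stay in a compact set, and this bounds $w(z)$.

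The fixed set is also discrete. If $z$ and $hz$ are fixed and $h$ is close to 1, then $h^{-1}uh$ and $h^{-1}vh$ are elements of the discrete group $\operatorname{Stab}(z)$ close to $u$ and $v$. So $h$ commutes with $u$ and $v$, and $h=1$. Hence there are only finitely many fixed points.

We remove them one at a time. Let $z$ be a fixed point of the current Schottky group. Since $M$ is not tetrahedral, some $g\in\Pi$ moves $z$. Take a small disc in the domain of discontinuity of the current group. Choose loxodromic $a,b\in\Pi$ with four distinct fixed points $a^\pm,b^\pm$ in this disc and with $gb^+\ne a^-$. For large $n$, any one of the elements $a^n$, $b^n$, $a^ngb^n$ can be added as a new Schottky generator. At least one of them moves $z$. After finitely many steps we obtain a Schottky group $\Lambda$ with no fixed point in $Z$.

The group $\Pi$ contains a closed orientable quasi-Fuchsian surface subgroup, by [14] in the closed case and by [6] in the cusped case. Take two copies of it, the group $\Lambda$, and a Schottky subgroup of rank $L$. For each of the four groups, choose a disc in its domain of discontinuity that is disjoint from its nontrivial translates.

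The limit set of $\Pi$ is the whole sphere. We can therefore conjugate the four groups in $\Pi$ so that the complements of these discs become pairwise disjoint. By Klein's combination theorem, the conjugates generate a convex cocompact free product $E=C*C'*\Lambda*F$. The manifold $H^3/E$ has a compact core $K$ that is a boundary connected sum of $\Sigma\times[0,1]$, $\Sigma'\times[0,1]$ and a handlebody. The sum is taken along $\Sigma\times\{0\}$ and $\Sigma'\times\{0\}$.

By the work of Agol and Wise [2, 23], geometrically finite subgroups of $\Pi$ are virtual retracts and are separable; see [5]. Scott's criterion [21] gives a subgroup $\Gamma$ of finite index that contains $E$, retracts onto it, and is such that $K$ embeds in $M_0=H^3/\Gamma$. This proves a).

The surfaces $\Sigma\times\{1\}$ and $\Sigma'\times\{1\}$ are disjoint, two-sided and incompressible in $M_0$. The retraction takes their fundamental classes to a basis of $H_2(E)$. It takes the classes of cusp tori to zero, since abelian subgroups of $E$ are cyclic. Hence the union of the two surfaces does not separate $M_0$.

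Let $A$ be the fundamental group of its complement, with base point in the interior of $K$. Then $A$ is finitely generated and contains $E$. The Seifert–van Kampen theorem gives the presentation in b). ∎
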